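\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PR}{\mathbb P}
\newcommand{\e}{\mathbf e}
\newcommand{\h}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\half}{\tfrac12}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}
\title{$k$-very ample linear systems on abelian varieties}
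\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

A line bundle on a projective variety is \emph{$k$-very ample} if its sections
can be prescribed arbitrarily on every subscheme of length $k+1$. For $k=1$
this is very ampleness. (All varieties in this paper are complex.) On an
abelian variety, the $(k+2)$-nd power of an ample line bundle is always
$k$-very ample \cite{BS1}. Primitive polarizations are much harder to handle,
and the basic case is that of type $(1,\ldots,1,d)$.

On a generic abelian surface, such a polarization is $k$-very ample exactly
when $d\ge 2k+3$ \cite{BS2}. In dimension $g\ge3$, Debarre, Hulek and Spandaw
\cite{DHS} proved that it is generically very ample for $d>2^g$, and conjectured
that $d\ge 2g+2$ suffices. Iyer \cite{Iy} showed that one needs $d\ge 2g+3$.
For arbitrary $k$, Ito \cite{It1}, using a criterion of Caucci \cite{C},
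obtained $k$-very ampleness for $d\ge\sum_{i=0}^g(k+1)^i$. For arbitrary types,
he obtained very ampleness when there are more than $2^{2g-1}$ sections
\cite{It2}. All these sufficient conditions are exponential in $g$.

We determine the exact threshold for every $k$, provided that $g$ is large in
terms of $k$. The result (corollary~\ref{cyclic}) is that a generic
polarization of type $(1,\ldots,1,d)$ is then $k$-very ample
\emph{if and only if}
\[
d\ \ge\ \begin{cases}
2g+3 & \text{for } k=1,\\
3g+3 & \text{for } k=2,\\
4g+5 & \text{for } k=3,\\
(k-1)(2g-k+2)+3 & \text{for } k\ge4.
\end{cases}
\]
Theorem~\ref{main} gives the exact criterion for all types $(d_1,\ldots,d_g)$,
except those for which $\bigoplus\Z/d_i\Z$ has a subgroup of bounded index
killed by $2$.

A count of constants suggests the threshold $(k+1)(g+1)$. We show that $k+1$
\emph{distinct} points are indeed always separated as soon as $d$ exceeds this
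number (corollary~\ref{points}). For $k\ge4$, however, the true threshold has
slope $2k-2$ in $g$. The last subschemes to be separated are Gorenstein schemes
with Hilbert function $(1,k-1,1)$ supported at torsion points.

Some lower bound on $g$ in terms of $k$ is necessary for these formulas. The
one given by our proof is very large and we have not computed it. We do not
determine the thresholds below that bound.

The necessary conditions are proved in \S2, by extending arguments of Iyer and
Van de Ven \cite{VV}. For sufficiency we differentiate a hypothetical linear
relation with respect to the periods and use the heat equation, in the manner of
Andreotti and Mayer \cite{AM}. As in \cite{DHS}, we then let part of the period
matrix go to infinity. Here the rank of the degeneration is independent of $g$,
and the limit is not required to be embedded. Instead we bound the dimension of
the set of limiting solutions (\S3). This yields a transversality theorem (\S4),
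which reduces the problem to linear algebra in the finite Heisenberg
group~(\S5).

\section{Linear relations on abelian varieties}

\subsection{Theta functions}

Vectors are rows, $qz$ is the standard bilinear product, $\e(z)=e^{2\pi iz}$,
and $\h_g$ is the Siegel space. Let $\cS_g$ be the space of functions
$\Q^g\to\C$ which, for some $N$, vanish outside $N^{-1}\Z^g$ and are
$N\Z^g$-periodic. We regard $\C[q]\otimes\cS_g$ as a space of functions of
$q\in\Q^g$. For $f$ in this space and $\tau\in\h_g$, put
\[
\theta_f(z)=\sum_{q\in\Q^g} f(q)\,\e(\half q\tau q+qz).
\]
This function is non-zero if $f$ is, and it satisfies the heat equation.
Multiplying $f$ by a polynomial $P$ amounts to applying $P(\partial/2\pi i)$.
For $\alpha,\beta\in\Q^g$,
\begin{equation}\label{shift}
\e(\half\alpha\tau\alpha+\alpha z)\,\theta_f(z+\alpha\tau+\beta)=\theta_{f'}(z),
\qquad f'(q)=f(q-\alpha)\,\e((q-\alpha)\beta).
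\end{equation}
For a subspace $V\subset\C^g$, let $\cP_m(V)$ be the space of polynomials of
degree $<m$ in the linear forms $q\mapsto qv$, $v\in V$.

Fix a type $D=\operatorname{diag}(d_1,\ldots,d_g)$ with $d_1|\cdots|d_g$. Let
$s$ be the number of even $d_i$, and set
\[
d=d_1\cdots d_g,\qquad h^-=\frac{d-2^s}2,\qquad
\kappa=\begin{cases}2&\text{if }4\mid d_g,\\1&\text{otherwise.}\end{cases}
\]
Let $H\subset\cS_g$ be the space of functions on $G=\Z^gD^{-1}/\Z^g$. The
$\theta_a$, $a\in H$, are the sections of a symmetric line bundle $L$ of type
$D$ on $A=\C^g/(\Z^g\tau+\Z^gD)$, and every line bundle of type $D$ is a
translate of one of these \cite{BL}. The odd sections form a space of
dimension $h^-$. The preimage of $K(L)$ in $\C^g$ is
$K_\tau=\Z^gD^{-1}\tau+\Z^g$.

Let $\Gamma$ be the set of operators on $H$ of the form
\[
(\gamma a)(q)=\chi(q)\,a(\pm q+u),\qquad u\in G,\ \chi\in\widehat G .
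\]
We call them \emph{translations} or \emph{reflections} according to the sign.
If $2G\neq0$, they form, up to scalars, a group of order $2d^2$. The translations
are a basis of $\End H$, and so are the reflections. A translation $\gamma\ne1$
has trace $0$. The trace of a reflection has absolute value $2^s$ if
$(u,\chi)$ is divisible by $2$, and is $0$ otherwise.

Suppose that the elements of a subgroup of $\Gamma$ of order $m$ can be rescaled
so as to form a group of operators. We call their average a \emph{projector of
order $m$}. There are finitely many projectors. Their ranks are their traces,
so a projector without reflections has rank $d/m$, and in general the rank is
at least
\begin{equation}\label{ranks}
\frac dm-2^{s-1},\qquad\text{and at least }\ \frac{d-\kappa2^s}4\ \text{ if }m=4.
\end{equation}
For the second bound, note that two reflections with non-zero trace can differ by
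a translation of order $2$ only if $4\mid d_g$. We also see that for
$\gamma\ne1$ a non-zero operator $c_1+c_2\gamma$ has rank at least $h^-$, and
that up to scalars only finitely many of these operators are singular.

\subsection{Relations}\label{relations}

The \emph{length} $\ell(P)$ of a polynomial is the dimension of the span of $P$
and all its derivatives. Let $V(P)$ be the smallest space of linear forms in which
$P$ can be written. Its dimension is that of the space of first derivatives of
$P$. Hence both $\dim V(P)$ and $\deg P$ are less than $\ell(P)$ if $P\neq0$.

A \emph{relation} is an identity
\[
\sum_j\theta_{P_ja}(x_j)=0\qquad\text{for all }a\in H,
\]
where the $x_j$ are distinct in $A$ and the $P_j$ are non-zero. Its length is
$\sum\ell(P_j)$. By Macaulay duality, $L$ is $k$-very ample if and only if there
is no relation of length at most $k+1$.

We put relations in a normal form. Sort the points into orbits of the group
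$z\mapsto\pm z+K_\tau$ and choose representatives $x_1,\ldots,x_t$ among them.
By \eqref{shift}, the relation becomes
\begin{equation}\label{normal}
\sum_{i=1}^t\theta_{\Phi_i(a)}(x_i)=0,\qquad
\Phi_i=\sum_{\gamma\in S_i}P_\gamma\otimes\gamma:\ H\to\C[q]\otimes H .
\end{equation}
Here $S_i\subset\Gamma$ contains $1$ and has one element for each point in the
$i$-th orbit. The lengths of the polynomials are unchanged.

Call $x=\alpha\tau+\beta$ (with $\alpha,\beta$ real) \emph{special} if
$2x\in K_\tau$. In that case, by \eqref{shift}, changing the sign of $z$ in
$\e(\alpha z)\theta_f(x+z)$ amounts to replacing $f$ with
\[
(\iota f)(q)=\e(-2(q+\alpha)\beta)\,f(-q-2\alpha).
\]
We have $\iota(Pa)=P^*\,\iota(a)$, where $P^*(q)=P(-q-2\alpha)$, and $\iota|_H$
is a multiple of a reflection. We call $P$ even or odd if $P^*=\pm P$.

If $x_i$ is special, we let $S_i$ consist of translations, and we replace
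$\Phi_i$ with $\half(1+\iota)\Phi_i$. This preserves \eqref{normal}. The map
$\Phi_i$ then has $2|S_i|$ terms, whose polynomials are multiples of the
$P_\gamma$ and the $P_\gamma^*$. Moreover
$\e(\alpha z)\theta_{\Phi_i(a)}(x_i+z)$ is an even function.

\subsection{Necessary conditions}

The next four statements hold for every $\tau$.

\begin{pro}\label{quadric}
Let $d_1=1$ and $2\le k\le g$. If $h^-\le(k-1)g-\binom{k-1}2$, then $L$ is not
$k$-very ample.
\end{pro}
\begin{proof}
Take $\alpha=\beta=(\half,0,\ldots,0)$ and $x=\alpha\tau+\beta$. Then
$(\iota a)(q)=-a(-q)$, so $\e(\alpha z)\theta_a(x+z)$ is even for odd $a$, and
odd for even $a$. The operators $c+Q(\partial)$, with $Q$ a quadratic form of
rank at most $k-1$, form a closed cone of dimension
$1+(k-1)g-\binom{k-1}2>h^-$. Hence some non-zero operator of this kind,
followed by evaluation at $0$, kills the $h^-$ even functions. It also kills the
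odd ones, and its length is at most $k+1$.
\end{proof}

The following argument is Iyer's \cite{Iy}, who credits the transversality in it
to Gross.

\begin{pro}\label{iyer}
Let $g$ be large. If $h^-\le g$, then $L$ is not very ample. If $4\mid d_g$ and
$d<4g+4+2^{s+1}$, then $L$ is not $3$-very ample.
\end{pro}
\begin{proof}
In the first case let $\Sigma=\{\pm1\}$ and let $H_0$ be the space of odd
sections. In the second, let $\Sigma$ be generated by $-1$ and the translation by
$(0,\ldots,0,d_g/2)$, and let $H_0$ consist of the odd sections invariant under
this translation. Then $\dim H_0=(d-2^{s+1})/4$. In both cases $\dim H_0\le g$.

Assume that $L$ is $(|\Sigma|-1)$-very ample. If $x$ is a common zero of $H_0$,
the functional $\theta\mapsto\sum_{\sigma\in\Sigma}\pm\theta(\sigma x)$, with
sign $-$ for the reflections, kills all sections. So $x$ is fixed by a
reflection and the terms cancel in pairs. The derivative of this functional with
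respect to $x$, in any non-zero direction, then has length $|\Sigma|$ and
therefore does not kill $H_0$. Thus the base scheme of $H_0$ consists of at most
$2\cdot4^g$ reduced points. But it has either positive dimension or length
$g!\,d$, a contradiction.
\end{proof}

In the next two proofs we put $N=L^g=g!\,d$.

\begin{pro}\label{trisecant}
If $g$ is large and $d\le 3g+2$, then $L$ is not $2$-very ample.
\end{pro}
\begin{proof}
We use Kleiman's iteration \cite{Kl}. Let $X$ be the blow-up of the diagonal of
$A\times A$, with exceptional divisor $E$. Let $h_1,h_2$ be the two pullbacks of
$c_1(L)$, and put $m=h_2-E$. Regard $X$ as a family over the first factor. Let $X'$
be the blow-up of the diagonal of $X\times_AX$, with exceptional divisor $E'$,
and let $m'$ be the pullback of $m$ from the second copy of $X$.

If $L$ is $2$-very ample, the sections vanishing at any point $x$ embed the
blow-up of $A$ at $x$. Successive evaluation then gives a quotient bundle of
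$\cO_{X'}^d$ with Chern roots $h_1$, $m$ and $m'-E'$. The kernel has rank less than
$3g$, so
\[
I=\int_{X'}\frac1{(1-h_1)(1-m)(1-m'+E')}=0 .
\]
For a blow-up with centre $Z$, normal Chern roots $n_i$ and exceptional divisor
$E$, the class $1/(u+E)$ pushes forward to $1/u-[Z]/\bigl(u\prod(u+n_i)\bigr)$.
Also $T_{X/A}=\cO(-E)^g+\cO(E)-\cO$ in K-theory. Hence
\begin{align*}
I&=\int_X\frac1{(1-h_1)(1-m)}\Bigl(N-\frac1{(1-h_1)^{g+1}}
-\frac1{(1-h_2)^g(1-h_2+2E)}\Bigr)\\
&=N^3-3\binom{2g+1}gN^2+2^{g+1}\binom{3g+2}gN .
\end{align*}
Since $N\ge g!$, this is positive for large $g$.
\end{proof}

\begin{pro}\label{kummer}
If $g$ is large and $h^-\le 2g+1$, then $L$ is not $3$-very ample.
\end{pro}
\begin{proof}
Assume that it is. Near a $2$-torsion point, in a suitable trivialization, the
odd sections are either all odd or all even functions. Let $\tilde A$ be the blow-up
of the points of the first kind, with exceptional divisor $F$. The odd sections
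generate $M=L(-F)$ and define a morphism $\psi:\tilde A\to\PR^{2g}$. A functional
which is anti-invariant under $-1$ kills the even sections. Therefore
$3$-very ampleness has the following consequences.
\begin{itemize}
\item $\psi(x)=\psi(y)$ only if $y=\pm x$, and $\psi$ is an immersion away from
the fixed locus of $-1$.
\item Near $F$, in coordinates $z=t(1,u)$, the map $\psi$ is an immersion as a
function of $(t^2,u)$. Indeed $c\,\partial_v^3+\partial_w$ has length at most $4$.
\item At a $2$-torsion point of the second kind, the bilinear Hessian $B$ of
$\psi$ satisfies $B(u,v)\neq0$ for $u,v\ne0$. Indeed $\partial_u\partial_v+c$ has
length at most $4$.
\end{itemize}
Let $X$ be the blow-up of the diagonal of $\tilde A\times\tilde A$, with
exceptional divisor $E$. The diagonal of $\PR^{2g}$ is the zero scheme of a
section of $\cO(1)\boxtimes T(-1)$. Pulling back and dividing by $E$, we get a
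section of a bundle $\cV$ of rank $2g$ on $X$. By the three statements above, its
zero scheme is the strict transform $R$ of the graph of $-1$, with its reduced
structure. (In the third case, put $u=x-y$ and $v=x+y$. Then
$\psi(x)-\psi(y)$ lies in the product of the ideals $(u)$ and $(v)$, and its
leading term is a non-zero multiple of $B(u,v)$.)

The variety $R$ is the blow-up of $A$ at all $2$-torsion points. Its exceptional
divisor is $E|_R$, which we write as $F+F'$. The double point formula and the
excess intersection formula \cite[\S9.3, \S6.3]{F} give
\[
(M^g)^2-\int_{\tilde A}\frac{(1+c_1(M))^{2g+1}}{c(T\tilde A)}
=\int_Xc_{2g}(\cV)=\int_R\frac{c(\cV)\,c(TR)}{c(TX)} .
\]
In K-theory we have $T\tilde A=\cO(-F)^g+\cO(F)-\cO$, and likewise for $TR$. Also
$TX=T_1(-E)+T_2+\cO(E)-\cO$, where $T_1,T_2$ are the pullbacks of $T\tilde A$, and
$\cV|_R=M(-E)^{2g+1}-\cO(-E)$. So both integrands are products of $O(g)$
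factors $(1+\eta)^{\pm1}$, where $\eta$ is a combination of $c_1(L)$, $F$ and $F'$
with bounded coefficients. These three classes have pairwise product zero, and
$|F^g|,|F'^g|\le4^g$. It follows that $(N-4^g)^2\le C^gN$ for an absolute constant
$C$, which is false for large $g$.
\end{proof}

\section{The limit equations}

In this section $\tau'\in\h_n$, and we write $\vartheta_f$ for the theta
functions of $\tau'$. Given a finite-dimensional subspace of $\cS_n$, choose an
integer $N$ which serves for all its elements and put
\[
\Lambda=N(\Z^n\tau'+\Z^n),\qquad B=\C^n/\Lambda,\qquad
\Lambda_\Q=\Q^n\tau'+\Q^n .
\]
The corresponding $\vartheta_a$ are sections of a symmetric ample line bundle
$M$ on $B$. For almost all $\tau'$, in the sense of Lebesgue measure, $B$ is simple.

We shall use Sard's theorem in the following form. If an analytic space maps to
a manifold, then over almost every point of the manifold, each point of the fibre
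lies on a local holomorphic section.

\subsection{Singular loci}

The next lemma follows the approach of \cite{AM} and \cite{CG}, in which the
tangent cones along a singular locus give conormal vectors in moduli.

\begin{lem}\label{sing}
Let $H'\subset\cS_n$ have dimension at most $h$. For almost all $\tau'$ and every
non-zero $a\in H'$, the locus $\vartheta_a=\nabla\vartheta_a=0$ has codimension at
least $\min(n/2,\,n^2/8h)$.
\end{lem}
\begin{proof}
Let $Z\subset B$ be a component of codimension $j\le n/2$, and let $\mu$ be the
multiplicity of $\vartheta_a$ at its general point $w$. Some derivative
$\partial^\beta\vartheta_a$ of order $\mu-2$ has non-zero Hessian $Q_w$ there. The
map $w\mapsto[Q_w]$ is rational on $Z$, and $\ker Q_w\supset T_wZ$.

The span $\cQ$ of the $Q_w$ has dimension at most $h$. Indeed, for almost all
$\tau'$, Sard's theorem allows us to deform $a$ with $\tau'$, together with any
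finite number of points $w_i$ of multiplicity $\ge\mu$. Differentiate
$\partial^\beta\vartheta_a(w_i)=0$ and use the heat equation. Every $Q_{w_i}$ is
then a combination of the $h$ symmetric matrices formed from the derivatives of the
coordinates of $a$.

Since $B$ is simple, a result of Ran \cite[lemma II.12]{R} says:
\begin{quote}
$(*)$ If $Z'\subset B$ is irreducible and $U$ is a space of linear forms on $\C^n$
with $\dim U\le\dim Z'$, then $U\to T_w^*Z'$ is injective for general $w\in Z'$.
\end{quote}
Let $\dim U\le n-j$. By $(*)$ we have $T_wZ+U^\perp=\C^n$, so that
$Q_w|_{U^\perp}\ne0$. Let $Z'$ be a component of a general fibre of
$w\mapsto[Q_w|_{U^\perp}]$. Along $Z'$, the spaces $T_wZ'\cap U^\perp$ lie in a
fixed proper subspace of $U^\perp$, namely the kernel of the restricted form.
Choose $\eta\notin U$ vanishing on this subspace. Then $U+\C\eta$ does not
inject into $T^*_wZ'$, so $\dim Z'\le\dim U$ by $(*)$.

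The forms $Q_w|_{U^\perp}$ therefore sweep out a cone of dimension greater than
$n-j-\dim U$. At a general $w$ the rank of $Q_w$ is locally constant, so the tangent
vectors to this cone are forms vanishing on $U^\perp\cap\ker Q_w$. With
$U'=U+(\ker Q_w)^\perp$ we get
\[
\dim U'\le\dim U+j,\qquad
\dim\cQ|_{U^\perp}-\dim\cQ|_{U'^\perp}>n-j-\dim U .
\]
Iterating from $U=0$ gives
$h\ge\sum_{i\ge1}\max(n-ij,0)\ge(n-j)^2/2j\ge n^2/8j$.
\end{proof}

\subsection{A dimension estimate}\label{limit}

Let $W=\cP_l(V_1)\otimes H_1$, where $V_1\subset\C^n$ and $H_1\subset\cS_n$ are
finite-dimensional subspaces. Let $\cN$ be a finite set. For $\nu\in\cN$, let
$y_\nu\in\C^n$ and $0\neq q_\nu\in\half\Z^r$ be given. For a complex $r\times n$
matrix $b$, put $p_\nu=y_\nu+q_\nu b$.

A \emph{solution} is a pair $(b,E)$, where $E\subset W^{\cN}$ is a subspace of
dimension $r$ such that
\begin{itemize}
\item[(a)] each projection $E\to W$ has rank at most $1$, and for $I\subset\cN$ the
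projection $E\to W^I$ is injective only if the $q_\nu$, $\nu\in I$, span $\Q^r$;
\item[(b)] every $(f_\nu)\in E$ satisfies
$\ \sum_\nu q_\nu\,\vartheta_{f_\nu}(p_\nu)=0\ $ and
$\ \sum_\nu\nabla\vartheta_{f_\nu}(p_\nu)=0$.
\end{itemize}
These are closed analytic conditions. A solution is \emph{separated} if
$p_\nu\pm p_\mu\notin\Lambda_\Q$ for all $\nu\ne\mu$.

\begin{pro}\label{dimension}
Assume that $B$ is simple, that $j\le n/2$, and that the locus
$\vartheta_a=\nabla\vartheta_a=0$ has codimension at least $j$ for all non-zero
$a\in H_1$. Then the space of solutions has dimension at most $r(n-j)+c_2$ at
every separated solution. The constant $c_2$ depends only on $r$, $|\cN|$
and $\dim W$.
\end{pro}
\begin{proof}
In this proof, ``bounded'' means bounded in terms of $r$, $|\cN|$ and $\dim W$.

\smallskip\noindent{\em Passing to a projective variety.}
Let $\cV$ be the vector bundle on $B$ obtained from $\C^n\times W$ by the
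identifications
\[
(p,f)\sim\bigl(p+\alpha\tau'+\beta,\ \e(\half\alpha\tau'\alpha+\alpha p)\,
f(\,\cdot+\alpha)\bigr),\qquad\alpha\tau'+\beta\in\Lambda .
\]
Filtering $W$ by degree shows that $\cV$ is an iterated extension of copies of
$M^{-1}$. By \eqref{shift}, the identification multiplies the function
$\vartheta_f(p+z)$ by $\e(-\alpha z)$.

Translate the rows of $b$ by elements of $2\Lambda$ and transform $E$ accordingly.
The first sum in (b) is unchanged, and the second changes by a linear function of
the first. So the solutions descend to a closed subvariety of the Grassmann bundle of
$\bigoplus p_\nu^*\cV$ over $(\C^n/2\Lambda)^r$. Let $Y$ be an irreducible
component through a separated point. It is projective. We are free to replace $Y$
by irreducible subvarieties of bounded codimension.

Through a non-torsion point of $B$ there passes a divisor containing no torsion
point, for instance a very general hyperplane section through it. Cutting $Y$ by
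the preimages of such divisors, we may assume that
\begin{equation}\label{notorsion}
\text{no }p_\nu\pm p_\mu\text{ with }\nu\ne\mu\text{ takes a torsion value on }Y .
\end{equation}

We shall use the following reduction. Let $\cK$ be a line bundle on $Y$, mapping
to a bundle of bounded rank which is an iterated extension of copies of a line
bundle $\cL$. After passing to bounded codimension, either the map is zero, or it
vanishes nowhere and $\cK\cong\cL$. To see this, take the smallest step of the
filtration which contains the image. If the induced map $\cK\to\cL$ has a zero,
pass to a component of its zero divisor and repeat.

Apply this to the maps $\det E\to\bigotimes_{\nu\in I}p_\nu^*\cV$, where $|I|=r$.
By (a), the sets $I$ for which the map is non-zero are the bases of a matroid,
which is now the same at every point of $Y$. Fix a basis $I$. The vectors $q_\nu$,
$\nu\in I$, span $\Q^r$. For each $\nu\in I$ there are two cases.

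\smallskip\noindent{\em First case: $\nu$ belongs to every basis.}
Then $E\cap p_\nu^*\cV$ is a line bundle. By the reduction, we may assume that it is
isomorphic to $p_\nu^*M^{-1}$. Let $\tilde Y$ be a resolution of $Y$. On its
universal cover we get a nowhere vanishing holomorphic map $f$ to $W$. The monodromy
of $f$ along a loop is $f\mapsto f(\,\cdot+\alpha)$, where $\alpha\tau'+\beta$ is
the period of $p_\nu$ along the loop.

Write $f=f_e+f_{e-1}+\cdots$ according to polynomial degree, with $f_e\ne0$. The
term $f_e$ is invariant, hence constant. If $e=0$, then (b) shows that $p_\nu(Y)$
lies in the singular locus of $\vartheta_f$.

If $e>0$, then $f_{e-1}$ has periods $\partial_\alpha f_e$. So for some $v\neq0$,
the class $\alpha\tau'+\beta\mapsto v\alpha$ in $H^1(B,\C)$ pulls back to the class
of a holomorphic form on $\tilde Y$. This class is not of type $(1,0)$, since it
vanishes on $N\Z^n$. Its $(0,1)$-part is killed by $p_\nu^*$, and so is the
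conjugate of that part. As $B$ is simple, $p_\nu$ is constant. In either event,
\[
\dim p_\nu(Y)\le n-j .
\]

\smallskip\noindent{\em Second case: $\nu$ can be exchanged for some $\mu\notin I$.}
Then $p_\nu^*M\cong p_\mu^*M$ on $Y$. Let $C\subset Y$ be an irreducible curve on
which $n_1p_\nu-n_2p_\mu$ is constant, for some integers $(n_1,n_2)\neq(0,0)$. We
claim that $p_\nu$ and $p_\mu$ are constant on $C$.

If not, the two pullbacks of $M$ have the same positive degree on $C$, so
$n_1=\pm n_2$. Thus $\zeta=p_\nu\mp p_\mu$ is constant on $C$. Since $M$ is symmetric,
the pullback of $t_{\pm\zeta}^*M\otimes M^{-1}$ by $p_\mu$ is trivial on $C$. The curve
$p_\mu(C)$ generates $B$, so pullback from $\Pic^0B$ to the normalization of $C$ has
finite kernel. Hence $\zeta$ is torsion, contrary to \eqref{notorsion}. This proves
the claim.

If $q_\nu$ and $q_\mu$ are proportional, it follows that $p_\nu$ is constant on $Y$.
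Otherwise they span a plane $\Pi$, and any curve in $Y$ contracted by $b\mapsto ub$ for
one non-zero integral $u\in\Pi$ is contracted by all these maps.

\smallskip\noindent{\em Conclusion.}
For a subspace $U\subset\Q^r$, let $\delta(U)$ be the dimension of the image of $Y$ under
the maps $b\mapsto ub$, $u\in U\cap\Z^r$, taken together. This function is subadditive.
For each $\nu\in I$, either $\delta(\Q q_\nu)\le n-j$, or $q_\nu$ lies in a plane $\Pi$
as above. For such a plane, $\delta(\Pi)\le n\le2(n-j)$, and
$\delta(U+\Pi)=\delta(U)$ whenever $U\cap\Pi\ne0$. Adding these lines and planes one
at a time, we get $\delta(\Q^r)\le r(n-j)$. The fibres of the Grassmann bundle have
bounded dimension, and the proposition follows.
\end{proof}

\section{Degeneration of the theta functions}

\begin{thm}\label{triple}
For every $m\ge1$ there are integers $r$ and $g_0$ such that, for $g\ge g_0$ and
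$d_r=1$, the set of $\tau\in\h_g$ with the following property is not a null set.

Let $x_1,\ldots,x_t\in\C^g$, with $t\le m$ and $x_i\pm x_j\notin K_\tau$ for
$i\ne j$. Let $\dim V\le m$, and let $f_i\in\cP_m(V)\otimes H$ be supported on at
most $mg$ cosets of $\Z^g$. Suppose that each function
$F_i(z)=\theta_{f_i}(x_i+z)$ has multiplicity $\ge2$ at $0$, and that their sum has
multiplicity $\ge3$. Then, for each $i$, either $F_i=0$, or $x_i$ is special and
$\e(\mu z)F_i(z)$ is odd for some $\mu\in\C^g$.
\end{thm}
\begin{proof}
The integer $r$ will be chosen at the end, in terms of $m$. Let $g\ge2r$ and
$n=g-r$, and write
\[
\tau=\begin{pmatrix}\tau_1&b\\{}^tb&\tau'\end{pmatrix},\qquad
\tau_1=\sigma+iT\,\mathbf 1_r,\qquad\tau'\in\h_n .
\]
Suppose that the property fails for almost all $\tau$. By Fubini's theorem, we can fix
$\sigma$ and $\tau'$ so that, for almost every $b$, it fails for arbitrarily large
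real $T$. We may assume that $\tau'$ gives a simple abelian variety. We may also assume
that lemma~\ref{sing} holds at $\tau'$ for each of the countably many spaces spanned
by finitely many functions
\begin{equation}\label{functions}
\e(q\beta)\,\mathbf 1_{\alpha+\Z^n}(q),\qquad\alpha,\beta\in\Q^n .
\end{equation}

Fix such a $b$, with $ub\notin\Lambda_\Q$ for all non-zero $u\in\Q^r$. Take a sequence of
counterexamples with $T\to\infty$. We pass to subsequences without further comment.
In particular, $t$ and the supporting cosets are constant, and $F_1$ violates the
conclusion. Our aim is a separated solution, in the sense of \S\ref{limit}, with this $b$.

\smallskip\noindent{\em Grouping the points.}
Neither the multiplicity conditions nor the conclusion change when each $F_i$ is
multiplied by an exponential $\e(\mu_iz)$. So we can reduce the $x_i$ modulo the
periods. Then $x_i=(\xi_i,y_i)\in\C^r\times\C^n$, the entries of
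$\operatorname{Im}\xi_i$ are at most $T+O(1)$ in absolute value, and
$y_i\to\bar y_i$. Introduce negative indices by $x_{-i}=-x_i$ and
$F_{-i}(z)=F_i(-z)$. These functions are of the same kind as before.

Let $u_{ij}\in\Z^r$ be the vector with $\bar y_i-\bar y_j\in u_{ij}b+\Lambda_\Q$, if there
is one. It is unique. Below we attach to each $R\ge1$ a number $R'\geq1$, depending only
on $m$, $r$ and $R$. Iterating $R\mapsto2R+2R'$ from $R=1$, we find within $4m^2+1$
steps an $R$ for which no $|u_{ij}|$ lies in $(R,\,2R+2R']$. Thus $R$ and $R'$ are bounded
in terms of $m$ and $r$, and the condition that $u_{ij}$ exists and $|u_{ij}|\le R$ is an
equivalence relation.

For each class $c$, choose $y_c$ so that $y_{-c}=-y_c$ and, for $i\in c$,
\[
\bar y_i=y_c+u_ib+\alpha_i\tau'+\beta_i,\qquad
u_i\in\half\Z^r,\quad|u_i|\le R,\quad\alpha_i,\beta_i\in\Q^n .
\]
If $c\ne-c$, one of the $\bar y_i$ will do. If $c=-c$, take $y_c=0$ and
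$u_i=\half u_{i,-i}$. The $u_i$ of one class lie in a single coset $u_c+\Z^r$. Put
$\mu_i=(u_i,\alpha_i)$ and
\[
F_c(z)=\sum_{i\in c}\e(\mu_iz)F_i(z).
\]
Then $F_{-c}(z)=F_c(-z)$, and $\sum_cF_c$ has multiplicity $\ge3$ at $0$.

We claim that $F_c\ne0$ for the class of $1$. For the periods $\lambda=\alpha\tau+\beta$
of $A$, the operators $F\mapsto\e(\half\alpha\tau\alpha+\alpha z)F(z+\lambda)$ commute. By
\eqref{shift}, $\e(\mu_iz)F_i$ is a generalized eigenfunction, with eigenvalues
$\e(\mu_i\lambda-\alpha x_i)$. The eigenvalues for $i$ and $j$ agree only if
$x_i-x_j\in K_\tau$. So the term with index $1$ can only be cancelled by the term with
index $-1$. In that case $x_1$ would be special and $\e(\mu_1z)F_1$ odd, which we have
excluded.

\smallskip\noindent{\em The Fourier--Jacobi coefficients.}
By \eqref{shift}, $\e(\mu_iz)F_i(z)=\theta_{f_i'}(x_i'+z)$, where
\[
x_i'=x_i-\mu_i\tau-(0,\beta_i)=(\xi_i',y_i').
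\]
Here $y_i'\to y_c$, and the entries of $\operatorname{Im}\xi'_i$ are at most
$(R+2)T$ in absolute value for large $T$. Because $d_r=1$, the function
$f_i'(q,\cdot)$ vanishes unless $q\in u_c+\Z^r$, and on this coset it is a polynomial
in $q$ of degree $<m$. Its values lie in $\cP_m(V')\otimes H'$. Here $V'$ is the
projection of $V$ to $\C^n$, and $H'$ is a fixed space spanned by at most $2m^2g$
functions \eqref{functions}. For $(\zeta,z)\in\C^r\times\C^n$ we get
\begin{gather*}
F_c(\zeta,z)=\sum_{q\in u_c+\Z^r}\e(\half q\tau_1q+q\zeta)\,\varphi_{c,q}(z+qb),\\
\varphi_{c,q}(z)=\sum_{i\in c}\e(q\xi_i')\,\vartheta_{f_i'(q,\cdot)}(y_i'+z).
\end{gather*}

Let $Z_c$ be the union, for $i\in c$, of the $(m-1)$-st infinitesimal neighbourhoods
of $y_i'$ in $y_i'+V'$. Its length is at most $l=2m^{m+1}$. Let $\cD_c$ be the dual
of its coordinate ring. We regard $\varphi_{c,q}$ as an element of $\cD_c\otimes H'$,
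where $\delta\otimes a$ stands for the function
$z\mapsto\delta(\vartheta_a(\cdot+z))$. As $q$ varies, these elements span a subspace
of dimension at most $l$, because $f_i'(q,\cdot)$ depends on $q$ through at most $m$
linear forms.

We may assume that $Z_c$ converges in the Hilbert scheme of $\C^n$, necessarily to a scheme
supported at $y_c$, and that these subspaces converge as well. A scheme of length
$\le l$ supported at $y_c$ lies in the $(l-1)$-st neighbourhood of $y_c$ in an
affine subspace of dimension $<l$. Hence all the limit subspaces lie in one space
\[
W=\cP_l(V_1)\otimes H_1,\qquad\dim V_1\le2ml,\quad H_1\subset H',\quad\dim H_1\le2ml^2,
\]
where, for the class $c$, an element $f\in W$ stands for the function $\vartheta_f(y_c+z)$.

Use a continuous norm on the bundle formed by the spaces $\cD_c\otimes H'$ over the
Hilbert scheme. Convergence in this bundle implies locally uniform convergence of
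the functions. By the usual growth estimate for theta functions,
\begin{equation}\label{growth}
|\varphi(z)|+|\nabla\varphi(z)|\le e^{C(1+|z|^2)}\,\|\varphi\|,
\end{equation}
with $C$ independent of $T$.

\smallskip\noindent{\em Discarding distant terms.}
In each coordinate of $q$, the sequence $\varphi_{c,q}$ satisfies a linear recurrence of
order at most $m_1=2m^2$. Its characteristic roots are the exponentials of the
corresponding entries of the $\xi_i'$. So, for large $T$, the maximum of $\|\varphi_{c,q}\|$ over a
box of side $m_1$ changes at most by a factor $e^{A_1T}$, in either direction, when the box
is moved by one step. Here and below, the $A_i$ depend only on $m$, $r$ and $R$.

Since some $F_c$ is non-zero, we can rescale all $f_i$ by a common factor so that the
maximum of $\|\varphi_{c,q}\|$, over all $c$ and all $q\in[0,m_1)^r$, is $1$. Then
\[
\|\varphi_{c,q}\|\le e^{A_2T(1+|q|)}\qquad\text{for all }c,q .
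\]
Moreover each box $2rm_1e_j+[0,m_1)^r$, for $j=1,\ldots,r$, contains a $q$ with
$\|\varphi_{c,q}\|\ge e^{-A_2T}$ for some $c$. These $r$ vectors are linearly independent,
and positive for the lexicographic order.

Put $\psi_{c,q}=\e(\half q\tau_1q)\varphi_{c,q}$. The vanishing of the second derivatives
of $\sum F_c$ gives, for all $\lambda\in\C^r$,
\begin{equation}\label{sums}
\sum_{c,q}(\lambda q)\,q\,\psi_{c,q}(qb)=0,\qquad
\sum_{c,q}(\lambda q)\,\nabla\psi_{c,q}(qb)=0 .
\end{equation}
The terms $(c,q)$ and $(-c,-q)$ are equal, so we may sum over $q>0$ only.

Let $|\lambda|=1$. By the lower bound above, one of the vectors $(\lambda q)\psi_{c,q}$
coming from the $r$ boxes has norm at least $e^{-A_3T}$. By the upper bound,
\eqref{growth} and the Gaussian factor, there is an $R'$, depending only on $m$, $r$ and $R$,
such that the terms with $|q|>R'$ contribute $o(e^{-A_3T})$ to \eqref{sums}. We take
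$R'$ so large that the ball $|q|\le R'$ contains the $r$ boxes.

Let $\cN$ be the set of pairs $(c,q)$ with $q\in u_c+\Z^r$, $q>0$ and $|q|\le R'$. The
$r$-dimensional spaces
\[
\bigl\{\,((\lambda q)\psi_{c,q})_{(c,q)\in\cN}\ ;\ \lambda\in\C^r\,\bigr\}
\]
converge to a subspace $E\subset W^{\cN}$. Condition (a) of \S\ref{limit} holds for
them and passes to the limit. Condition (b) follows from \eqref{sums}. So $(b,E)$ is
a solution, with $p_{(c,q)}=y_c+qb$.

This solution is separated. Indeed, suppose that $y_c+qb\equiv y_{c'}+q'b$ modulo
$\Lambda_\Q$, where $q\in u_c+\Z^r$ and $q'\in u_{c'}+\Z^r$ have norm at most $R'$. For
$i\in c$ and $j\in c'$ we get $u_{ij}=(u_i-q)-(u_j-q')$, which has norm at most $2R+2R'$.
Hence $c=c'$ and $q=q'$. This deals with differences. For sums, apply it to
$(-c',-q')$, and recall that $q$ and $q'$ are both positive.

\smallskip\noindent{\em Counting parameters.}
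We have found a separated solution for almost every $b$. There are countably many
possibilities for $H'$, $\cN$, $\dim V_1$ and $\dim H_1$. The remaining data are the
$y_c$, $V_1$ and $H_1$. They vary in a manifold of dimension at most $c_1g$, where
\emph{$c_1$ depends only on $m$}.

Consider the spaces of solutions with these data allowed to vary. Their components of
dimension less than $rn$ map to a null set of matrices $b$. So some separated solution
lies on a component of dimension at least $rn$. With its data $y_c$, $V_1$, $H_1$ fixed,
the space of solutions still has dimension at least $rn-c_1g$ at this point.

By lemma~\ref{sing}, proposition~\ref{dimension} applies with $j=g/64m^2$. Thus
\[
rg/64m^2\le c_1g+c_2,
\]
where $c_2$ is bounded in terms of $m$ and $r$. Choose $r\ge64m^2(c_1+1)$. We get
$g\le c_2$, which is a contradiction for large $g$.
\end{proof}

Now fix $\ell$, and consider relations of length at most $\ell$ in the normal form of
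\S\ref{relations}. A \emph{pattern} consists of
\begin{itemize}
\item the number $t$, the set of indices $i$ for which $x_i$ is special, and the
coordinates $(\alpha,\beta)$ of these special points;
\item a constructible set $\cF$ of tuples $\Phi=(\Phi_1,\ldots,\Phi_t)$ of the form
described in \S\ref{relations}, stable under multiplication of each $\Phi_i$ by a
non-zero scalar.
\end{itemize}
The \emph{size} of the pattern is $t'g+\dim\cF$, where $t'$ is the number of
non-special $x_i$. We regard $\Phi$ as a linear map $H\to(\C[q]\otimes H)^t$. The pattern
is \emph{overdetermined} if $\rk\Phi$ is at least the size for every $\Phi\in\cF$.

\begin{cor}\label{expected}
There is an $r$ depending on $\ell$ such that the following holds for large $g$ and
$d_r=1$. Given countably many overdetermined patterns, the set of $\tau$ which admit no
relation with one of these patterns is not a null set.
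\end{cor}
\begin{proof}
After stratifying, we may assume that each $\cF$ is smooth. Apply theorem~\ref{triple}
with $m=4\ell^2$. By Sard's theorem, after discarding a null set of $\tau$, we may assume
that every relation with one of the patterns deforms with $\tau$ within its pattern.

Suppose that there is such a relation, and let $N$ be the size of its pattern. Then
$N\le2\ell g$ for large $g$. Impose on $a\in H$ the conditions
\[
\nabla\theta_{\Phi_i(a)}(x_i)=0\quad(x_i\text{ non-special}),\qquad
\sum_i\theta_{\dot\Phi_i(a)}(x_i)=0\quad(\dot\Phi\in T_\Phi\cF).
\]
There are fewer than $N$ of them, since $\dot\Phi=\Phi$ gives the empty condition. As
$\rk\Phi\ge N$, there is a set of $N$ elements of $G$ such that $\Phi$ is injective on
the functions supported there. So some $a$ supported on this set satisfies the conditions
and has $\Phi(a)\ne0$.

Put $F_i(z)=\theta_{\Phi_i(a)}(x_i+z)$. Rescaling $\Phi_i$ is a direction in $\cF$, so
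$F_i(0)=0$. If $x_i$ is special, then $F_i$ is an even function times an exponential, so
its gradient vanishes too. Thus all $F_i$ have multiplicity $\ge2$. Differentiating
\eqref{normal} with respect to $\tau$ and using the heat equation, we see that
$\sum F_i$ has multiplicity $\ge3$.

Each $\Phi_i(a)$ is supported on at most $2\ell N\le mg$ cosets. A non-zero even function
times an exponential is never odd. So theorem~\ref{triple} gives $F_i=0$ for all $i$,
contrary to $\Phi(a)\ne0$.
\end{proof}

\section{$k$-very ampleness in the case $g\gg k$}

It remains to compare ranks and sizes. We fix $\ell=k+1$. The symbol $O(1)$ denotes a
quantity bounded in terms of $\ell$. The symbol $o(1)$ denotes one which tends to $0$,
uniformly, as $g$ and $|2G|=d/2^s$ tend to infinity.

The first half of the following proof is a variant of Meshulam's uncertainty inequality
for finite groups \cite{Me}.

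\begin{lem}\label{uncertainty}
Let $\Phi=\sum_{\gamma\in S}P_\gamma\otimes\gamma$, where $|S|=O(1)$ and the $P_\gamma$ lie
in any vector space. Let $\emptyset\ne S'\subset S$, and let $\delta$ be the dimension of
the span of all the $P_\gamma$ modulo the span of those with $\gamma\notin S'$. Then
\[
\rk\Phi\ge\bigl(\delta/|S'|-o(1)\bigr)d .
\]
\end{lem}
\begin{proof}
Passing to a quotient, we may assume that $S'=S$. Let $\Phi'$ be obtained from $\Phi$ by
changing the signs of the reflections. The pairs $\tilde\gamma=(\gamma,\pm\gamma)$, with
sign $-$ for reflections, form a basis of the algebra $\End H\times\End H$. Applying linear
forms to $\sum P_\gamma\otimes\tilde\gamma$, we get a $\delta$-dimensional subspace of this
algebra, supported on $S$. The left ideal $J$ which it generates has dimension
$d(\rk\Phi+\rk\Phi')$.

Choose $\Gamma_0\subset\Gamma$ giving a basis of the quotient by $J$. Every translate
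$\gamma S$ contains at most $|S|-\delta$ elements of $\Gamma_0$. Averaging over $\gamma$
gives $|\Gamma_0|\le2d^2(1-\delta/|S|)$. Hence
\[
\rk\Phi+\rk\Phi'\ge2d\delta/|S| .
\]

We now show that the two ranks differ by $o(1)d$. Let $U\subset G$ be the set of shifts
$u$ which occur in $S$. It is enough to find $\sigma:G\to\{\pm1\}$ such that
$\sigma(\pm q+u)=\pm\sigma(q)$ for all $u\in U$ and all but $o(1)d$ values of $q$.
Conjugation by $\sigma$ then turns $\Phi$ into $\Phi'$, up to a map of rank $o(1)d$.

Let $\epsilon>0$. The sets $B_j=\{\sum_{u\in U}n_uu\,;\,|n_u|\le j\}$ grow at most
polynomially. So $|B_{j+1}|\le(1+\epsilon)|B_j|$ for some $j$ bounded in terms of $|S|$ and
$\epsilon$. Fix signs $\sigma_0(q)$ with $\sigma_0(-q)=-\sigma_0(q)$ when $2q\ne0$, and order
the pairs $\{q,-q\}$ at random. When $q+B_j$ is disjoint from its negative, let $\sigma(q)$
be the value of $\sigma_0$ on the first element of $q+B_j$. Otherwise let $\sigma(q)=1$.

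For all but $2^s|B_{j+1}|^2$ values of $q$, the set $q+B_{j+1}$ is disjoint from its
negative. For such $q$ we have $\sigma(-q+u)=-\sigma(q-u)$, and each equality
$\sigma(q\pm u)=\sigma(q)$ has probability at least $1-2\epsilon$. So for some ordering
the exceptional $q$ have proportion at most $4|U|\epsilon+o(1)$. As $\epsilon$ is arbitrary,
the lemma follows.
\end{proof}

\begin{lem}\label{stable}
Let $f=\sum_{\gamma\in S}c_\gamma\gamma$, with $1\in S$, $|S|=m=O(1)$ and all $c_\gamma\ne0$.
Then either $f$ is a multiple of a projector of order $m$, or
$\rk f\ge\bigl(2/(2m-1)-o(1)\bigr)d$.
\end{lem}
\begin{proof}
For $\gamma\in S$, the operators $f$ and $\gamma f$ have the same kernel, and together they
involve at most $2m-1$ elements of $\Gamma$. If they are not proportional, apply
lemma~\ref{uncertainty} to the pair $(f,\gamma f)$. If they are proportional for all
$\gamma\in S$, then $S$ is a subgroup. Rescale its elements so that $\gamma f=f$. They then form
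a group of operators, and $f$ is a multiple of their sum.
\end{proof}

For a relation in normal form, put $V_i=\sum_{\gamma\in S_i}V(P_\gamma)$ and
\[
w_i=\begin{cases}\dim V_i&\text{if $x_i$ is special,}\\ \dim V_i+1&\text{otherwise,}\end{cases}
\qquad w=\sum_iw_i .
\]
We consider patterns on which the $S_i$, the lengths $\ell(P_\gamma)$ and the $w_i$ are
constant, and we subdivide them further as needed. Such a pattern has size at most
$wg+O(1)$.

Suppose that $d\ge\mu g-O(1)$ for some constant $\mu>0$, and that
$\rk\Phi\ge(\rho-o(1))d$ for a constant $\rho>w/\mu$. Then the pattern is overdetermined once
$g$ and $|2G|$ are large, and we say that it \emph{has slack}. Only finitely many values of
$\rho$ will occur. By lemma~\ref{uncertainty} we can always take $\rho=1/2\ell$, so patterns
with $w=0$ have slack.

\begin{pro}\label{reduced}
Assume that every projector of order $m$ dividing $\ell$ has rank at least $(\ell/m)(g+1)$.
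If $g$ and $|2G|$ are large, the relations of length at most $\ell$ with constant polynomials
are covered by countably many overdetermined patterns.
\end{pro}
\begin{proof}
The case $m=1$ gives $d\ge\ell(g+1)$, so we take $\mu=\ell$. Here $w=t'$, and we may assume
that $t'>0$. Let $m$ be the least value of $|S_i|$ for a non-special $x_i$. Then $t'm\le\ell$, and
we can take $\rho=1/m$. So there is slack unless $t'm=\ell$. In that case no $x_i$ is special
and all $S_i$ have $m$ elements. By lemma~\ref{stable}, there is still slack unless each
$\Phi_i$ is a multiple of a projector of order $m$. The size is then $(\ell/m)(g+1)$, and the
hypothesis applies.
\end{proof}

For non-reduced points, the relevant weights are
\[
\mu(l)=\max(l,\,2l-4),\qquad\mu_i=\sum_{\gamma\in S_i}\mu(\ell(P_\gamma)).
\]

\begin{lem}\label{weights}
We have $\rk\Phi_i\ge(w_i/\mu_i-o(1))d$ for each $i$. Consequently
$\rk\Phi\ge\bigl(w/\sum\mu_i-o(1)\bigr)d$.
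\end{lem}
\begin{proof}
Write $\ell_\gamma=\ell(P_\gamma)$, and go through $S_i$ in order of increasing length. At each
step add $P_\gamma$, together with $P_\gamma^*$ if $x_i$ is special. Let $\delta_\gamma$ be the
increase in the dimension of the span of the polynomials. Let $e_\gamma$ be the increase in the
dimension of the sum of the spaces $V(P)$. Then $e_\gamma<\ell_\gamma$, and $e_\gamma=0$ if
$\delta_\gamma=0$. For non-special $x_i$, this gives
\[
w_i\le\sum\delta_\gamma\,\mu(\ell_\gamma).
\]

For special $x_i$, we claim that $2e_\gamma\le\delta_\gamma\,\mu(\ell_\gamma)$, so that
$2w_i\le\sum\delta_\gamma\,\mu(\ell_\gamma)$. This is clear unless $\delta_\gamma=1$ and
$\deg P_\gamma\ge2$. In that case, either the even or the odd part of $P_\gamma$ lies in the previous
span. Now $e_\gamma$ is the dimension of the space of derivatives $\partial_uP_\gamma$ in the
directions $u$ which kill all previous polynomials. These derivatives all have the same
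parity. The derivatives of $P_\gamma$ of positive order span a space of dimension
$\ell_\gamma-1$, which contains both $1$ and a polynomial of degree $1$. Hence
$e_\gamma\le\ell_\gamma-2$, which proves the claim.

Let $S^{(j)}$ be the set of $\gamma\in S_i$ with $\mu(\ell_\gamma)\ge j$. Then
\[
\sum_{j\ge1}|S^{(j)}|=\mu_i,\qquad
\sum_{j\ge1}\sum_{\gamma\in S^{(j)}}\delta_\gamma=\sum_\gamma\delta_\gamma\,\mu(\ell_\gamma).
\]
Let $S'$ consist of the terms of $\Phi_i$ coming from $S^{(j)}$. There are $|S^{(j)}|$ of them,
or twice as many if $x_i$ is special. For some $j$, the ratio $\delta/|S'|$ of
lemma~\ref{uncertainty} is therefore at least $w_i/\mu_i$. The last assertion holds because
$\max(w_i/\mu_i)\ge w/\sum\mu_i$.
\end{proof}

\begin{thm}\label{main}
For every $k\ge1$ there is a constant $c(k)$ with the following property. Let $(A,L)$ be a
generic polarized abelian variety of dimension $g\ge c(k)$ and type $(d_1,\ldots,d_g)$, with
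$d\ge2^sc(k)$. Then $L$ is $k$-very ample if and only if
\[
d\ \ge\ \begin{cases}
2g+2+2^s&\text{for }k=1,\\
3g+3&\text{for }k=2,\\
4g+4+\kappa2^s&\text{for }k=3,\\
(k-1)(2g-k+2)+2+2^s&\text{for }k\ge4 .
\end{cases}
\]
If the inequality fails, no line bundle of this type is $k$-very ample.
\end{thm}
\begin{proof}
If the inequality fails, then $d=O(1)g$, so $d_1=1$ for large $g$. Propositions~\ref{quadric}
to~\ref{kummer} then give the last assertion.

Assume that the inequality holds. Being $k$-very ample is an open condition and the moduli
space is irreducible, so it suffices to find one good $\tau$.

We may assume that $d_r=1$, with $r$ as in corollary~\ref{expected}. Otherwise, $L$ is the
pullback by an isogeny $\pi$ of a line bundle $L'$ of type
$(1,\ldots,1,d_{r+1},\ldots,d_g)$. This type has degree at least $2^{g-r}$, and its group $G'$
satisfies $|2G'|\ge|2G|^{1/2}$. So, after enlarging $c(k)$, the case $d_r=1$ applies to it. Now
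$\pi_*L$ is a sum of translates of $L'$. If these are $k$-very ample, then $H^0(L)$ surjects
onto $H^0(L|_{\pi^{-1}\pi(Z)})$ for every $Z$ of length $k+1$, so $L$ is $k$-very ample.

By corollary~\ref{expected}, we have to cover all relations of length at most $\ell=k+1$ by
overdetermined patterns. We have $d\ge\mu(\ell)g-O(1)$. By lemma~\ref{weights}, there is slack
whenever $\sum\mu_i<\mu(\ell)$.

\smallskip\noindent{\em The case $k\ge4$.}
Here $\mu(\ell)=2\ell-4>\ell$. Since $\mu(l)=2l-\min(l,4)$, we have $\sum\mu_i<\mu(\ell)$ unless
the relation consists of a single point, with a polynomial $P$ of length $\ell$. If the point is
not special, or if $P^*\ne\pm P$, then $\Phi$ is injective and $w\le\ell$, so there is slack.

Otherwise $\rk\Phi\ge h^-$, and there is slack unless $w\ge\ell-2$. In that case the first
derivatives of $P$ span a space of dimension at least $\ell-2$, and their parity is opposite to
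that of $P$. So the derivatives of even order span a space of dimension at most $2$.

If $P$ were odd, the derivatives of even order and those of odd order would span spaces of equal
dimension. Indeed, the pairing $(\Delta,\Delta')\mapsto(\Delta\Delta'P)(-\alpha)$ on differential operators
modulo the annihilator of $P$ is perfect, and it would pair even with odd. This is impossible for
$\ell\ge5$. Hence $P$ is even and of degree $2$. It is the sum of a constant and a quadratic form
of rank $k-1$ in $q+\alpha$. This pattern has size
\[
1+(k-1)g-\binom{k-1}2,
\]
and our hypothesis says exactly that this is at most $h^-$.

\smallskip\noindent{\em The case $k\le3$.}
Here $\mu(\ell)=\ell$. By \eqref{ranks}, the hypothesis of proposition~\ref{reduced} holds.
Moreover $h^-\ge(\ell/2)(g+1)$ if $\ell$ is even. We may therefore assume that $\Phi_1$ involves
a non-constant polynomial.

A polynomial of length $3$ is the sum of an affine function and a square $v^2$ of a linear form.
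One of length $4$ is the sum of an affine function and either $vv'$ or $v^3+vv'$. So the
polynomials of length $l\le4$ depend on at most $(l-1)g+1$ parameters. Every pattern thus has
size at most $\ell(g+1)\le d$, and we may assume that $\Phi$ is not injective. Then, in each
$\Phi_i$, every polynomial lies in the span of those of the other terms. Three cases remain.

(i) \emph{$x_1$ is not special.} Then $\ell=4$ and $\Phi=P\otimes(1+c\gamma)$, where $P$ has
length $2$ and $1+c\gamma$ is singular. The size is $2g+1$, and the rank is at least $h^-$.

(ii) \emph{$x_1$ is special and its orbit has one non-constant polynomial $P$.} Then
$P^*=\pm P$ modulo constants, and $\rk\Phi\ge h^-$. If $\ell(P)=4$, there is no other point and
$P$ is even or odd, so the size is at most $2g$.

If $\ell(P)\le3$, then $w_1=1$, and there is slack unless $w\ge\ell/2$. For $\ell=2$ the size is
at most $g+1$. For $\ell\ge3$ we need a second orbit with $w_2>0$. This cannot be a single
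non-special point, since $\Phi$ is not injective. So $\ell=4$ and $\ell(P)=2$. The second orbit is
either a special point of length $2$, or two non-special points with a singular operator
$c_1+c_2\gamma$. In both cases the size is at most $2g+2\le h^-$.

(iii) \emph{$x_1$ is special and its orbit has two polynomials $P,P'$ of length $2$.} Then
$\ell=4$, and the size is at most $2g+2$. If $V(P)\ne V(P')$, working modulo $1$ and $P'$ gives
$\rk\Phi\ge h^-$.

If $V(P)=V(P')$, then $w=1$, and $\Phi$ has four terms. By lemmas~\ref{uncertainty}
and~\ref{stable}, there is slack unless $\Phi$ is the tensor product of a polynomial and a
projector of order $4$. In that case the size is at most $g+1$, and the rank is at least $g+1$.

All these patterns are overdetermined, which proves the theorem.
\end{proof}

\begin{cor}\label{cyclic}
Let $k\ge1$, let $g$ be large in terms of $k$, and let $(A,L)$ be generic of dimension $g$ and
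type $(1,\ldots,1,d)$. Then $L$ is $k$-very ample if and only if $d$ is at least
\[
2g+3\ \ (k=1),\qquad 3g+3\ \ (k=2),\qquad 4g+5\ \ (k=3),
\]
\[
(k-1)(2g-k+2)+3\ \ (k\ge4).
\]
\end{cor}
\begin{proof}
Here $2^s=1$ if $d$ is odd and $2^s=2$ if $d$ is even. Considering $d$ modulo $4$, one sees that
these inequalities are equivalent to those of theorem~\ref{main}. They imply $d\ge2c(k)$ for
large $g$. Their necessity, for all $d$, follows from propositions~\ref{quadric}
to~\ref{kummer}.
\end{proof}

\begin{cor}\label{points}
Let $g$ be large in terms of $\ell$, and let $(A,L)$ be generic of type $(1,\ldots,1,d)$. Assume
that $d\ge\ell(g+1)$, with strict inequality if $\ell$ is even. Then any $\ell$ distinct points of
$A$ impose independent conditions on $|L|$.
\end{cor}
\begin{proof}
A projector of order $m$ has rank $d/m$ if $m$ is odd, and at least $d/m-1$ if $m$ is even. Ranks are
integers, so proposition~\ref{reduced} applies. By corollary~\ref{expected}, the assertion holds for
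a set of $\tau$ which is not null. As it is a constructible condition on the moduli space, it holds
generically.
\end{proof}

\begin{rems}
(i) Corollary~\ref{points} is sharp up to a constant. Let $Y\subset A^\ell$ be cut out by
requiring each difference $x_i-x_j$, $i<j$, to lie on a divisor not containing $0$, the divisors being chosen so that $Y$ is
non-empty. The top Segre class of $\bigoplus\operatorname{pr}_i^*L$ on a component of $Y$ is non-zero.
So the conclusion forces $d\ge\ell(g+1)-\binom\ell2$.

(ii) Neither hypothesis of theorem~\ref{main} can be dropped. For fixed $g$, the bound for
$k\ge4$ becomes negative when $k$ is large. For type $(1,\ldots,1,2,\ldots,2)$ all sections are
even, so $L$ is never $2$-very ample, however large $d$ is.
\end{rems}

\begin{thebibliography}{DHS}
\bibitem[AM]{AM} A.~Andreotti, A.~Mayer, On period relations for abelian integrals on algebraic
curves, Ann. Scuola Norm. Sup. Pisa 21 (1967), 189--238.
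\bibitem[BL]{BL} Ch.~Birkenhake, H.~Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.
\bibitem[BS1]{BS1} Th.~Bauer, T.~Szemberg, Higher order embeddings of abelian varieties,
Math. Z. 224 (1997), 449--455.
\bibitem[BS2]{BS2} Th.~Bauer, T.~Szemberg, Primitive higher order embeddings of abelian surfaces,
Trans. Amer. Math. Soc. 349 (1997), 1675--1683.
\bibitem[C]{C} F.~Caucci, Higher order embeddings via the basepoint-freeness threshold,
arXiv:2404.03942.
\bibitem[CG]{CG} C.~Ciliberto, G.~van der Geer, Andreotti--Mayer loci and the Schottky problem,
Doc. Math. 13 (2008), 453--504.
\bibitem[DHS]{DHS} O.~Debarre, K.~Hulek, J.~Spandaw, Very ample linear systems on abelian
varieties, Math. Ann. 300 (1994), 181--202.
\bibitem[F]{F} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[It1]{It1} A.~Ito, Higher syzygies on general polarized abelian varieties of type
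$(1,\ldots,1,d)$, arXiv:2011.09687.
\bibitem[It2]{It2} A.~Ito, Projective normality and basepoint-freeness thresholds of general
polarized abelian varieties, arXiv:2204.10035.
\bibitem[Iy]{Iy} J.~N.~Iyer, Linear systems on abelian varieties of dimension $2g+1$,
Proc. Amer. Math. Soc. 130 (2002), 959--962.
\bibitem[Kl]{Kl} S.~Kleiman, Multiple-point formulas I: Iteration, Acta Math. 147 (1981), 13--49.
\bibitem[Me]{Me} R.~Meshulam, An uncertainty inequality for groups of order $pq$,
European J. Combin. 13 (1992), 401--407.
\bibitem[R]{R} Z.~Ran, On subvarieties of abelian varieties, Invent. Math. 62 (1981), 459--479.
\bibitem[VV]{VV} A.~Van de Ven, On the embedding of abelian varieties in projective spaces,
Ann. Mat. Pura Appl. 103 (1975), 127--129.
\end{thebibliography}

\end{document}
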